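\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ext}[1]{\widehat{#1\,{\rm d}\sigma}}
\newcommand{\para}{\par\medskip\noindent}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Reverse Littlewood--Paley, with and without loss]{Reverse Littlewood--Paley inequalities for the sphere, with and without loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in every dimension, the lossless reverse Littlewood--Paley inequality for functions constant at scale $\delta^{1/2}$ from which Carbery deduced sharp Kakeya and restriction estimates, and we show that for $n\geq3$ no finer scale is possible. For arbitrary functions we prove the inequality with constant $(\log 1/\delta)^{(n-1)/2n}$. This exponent cannot be lowered below $(n-2)/2n$.
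\end{abstract}

\maketitle

\section{Introduction}
\noindent
Fix $n\geq2$ and $C_0\geq1$, and put $p=2n/(n-1)$. For $0<\delta\leq1/2$ choose a maximal $\delta^{1/2}$-separated set $\{\xi_\alpha\}\subset\mathbb{S}^{n-1}$, and let $E_\alpha$ be the cap of radius $C_0\delta^{1/2}$ about $\xi_\alpha$. We study two forms of the reverse Littlewood--Paley inequality. The first is
\begin{equation}\label{global}
\Big\|\sum_\alpha f_\alpha\Big\|_{L^p(\R^n)}\leq C\,\Big\|\Big(\sum_\alpha|f_\alpha|^2\Big)^{1/2}\Big\|_{L^p(\R^n)}
\end{equation}
for Schwartz functions $f_\alpha$ with Fourier support within $C_0\delta$ of $E_\alpha$. The second is
\begin{equation}\label{local}
\Big\|\sum_\alpha\ext{g_\alpha}\Big\|_{L^p(B(0,\delta^{-1}))}\leq C\,\Big\|\Big(\sum_\alpha|\ext{g_\alpha}|^2\Big)^{1/2}\Big\|_{L^p(B(0,\delta^{-1}))},
\end{equation}
where $g_\alpha$ is supported in $E_\alpha$ and $\ext{g}(x)=\int e^{ix\cdot\xi}g(\xi)\,{\rm d}\sigma(\xi)$. We say that $g_\alpha$ is {\em constant at scale} $\delta^{1/2}/K$ if
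\begin{equation}\label{scale}
\|g_\alpha\circ O-g_\alpha\|_2^2\leq K\delta^{-1/2}\|O-I\|\,\|g_\alpha\|_2^2\qquad\text{for all }O\in SO(n).
\end{equation}
With $K\sim1$ this covers multiples of bump functions adapted to $E_\alpha$, and of characteristic functions of convex $\delta^{1/2}$-cells.

\para
For $n=2$, \eqref{global} holds with $C$ independent of $\delta$ by an argument of Fefferman \cite{F}. Carbery \cite[Proposition 1]{C} took as a hypothesis that \eqref{local} holds with $C$ independent of $\delta$ for functions constant at scale $\delta^{1/2}$. He deduced the Kakeya maximal estimate on $L^n$, with constant $(\log N)^{(n-1)/n}$ for tubes of eccentricity $N$, and the restriction estimate
\begin{equation}\label{restr}
\|\ext{g}\|_{L^p(B(0,R))}\leq C_n(\log R)^{\frac{n-1}{2n}}\|g\|_{L^p(\mathbb{S}^{n-1})}.
\end{equation}

\para
In October 2026 OpenAI \cite{O} proved the local smoothing conjecture in all dimensions, with a loss $(\log1/\delta)^{2/p}$ at the critical exponent; see \cite{W} for an exposition. From the constructions of \cite{O}, Temur \cite{T} obtained the square function estimate for the cone, and hence \eqref{global}, with $C\lesssim(\log1/\delta)^{5/p}$. For the cone a loss of at least $(\log 1/\delta)^{1/p}$ is necessary \cite{T}, and this is the exact order for the cone in $\R^3$ \cite{CDW}. None of these results gives Carbery's hypothesis, which allows no loss. Our first result is that the hypothesis is true, so that it can be removed from his proposition.

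\begin{proposition}\label{step}
Let $n\geq2$ and $K\geq1$. For functions $g_\alpha$ constant at scale $\delta^{1/2}/K$, inequality \eqref{local} holds with $C$ depending only on $n$, $C_0$ and $K$.
\end{proposition}

\noindent
For arbitrary functions we reduce the exponent $5/p$ to $1/p$. Write $\xi=(\xi',\xi_n)$.

\begin{proposition}\label{upper}
Inequality \eqref{global} holds with
$$C\lesssim\Big(\log\frac1\delta\Big)^{\frac{n-1}{2n}}.$$
More precisely, let $K_1,\dots,K_{n-1}\geq2$. Suppose that every $\alpha$ which occurs satisfies $\xi_{\alpha,n}>0$, $|\xi_\alpha'|\leq1/8$ and $|\xi_{\alpha,j}|\leq K_j\delta^{1/2}$ for $j<n$. Then \eqref{global} holds with $C\lesssim(\log K_1\cdots\log K_{n-1})^{1/2n}$.
\end{proposition}

\noindent
One example shows how far these statements could be improved.

\begin{proposition}\label{lower}
Let $n\geq3$ and let $K\leq\delta^{-1/2}$ be large. If \eqref{local} holds for all $g_\alpha$ constant at scale $\delta^{1/2}/K$, then
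$$C\gtrsim(\log K)^{\frac{n-2}{2n}}(\log\log K)^{-\frac{n-1}{2n}}.$$
The constant in \eqref{global} obeys the same bound with $K=\delta^{-1/2}$.
\end{proposition}

\noindent
Thus for $n\geq3$ the lossless inequality holds for functions constant at scale $\rho=\rho(\delta)$ if and only if $\rho\gtrsim\delta^{1/2}$. The example has its frequencies in a band $|\xi_1|\lesssim(\log1/\delta)^{n-2}\delta^{1/2}$ near the pole. For such functions Propositions \ref{upper} and \ref{lower} agree up to a power of $\log\log1/\delta$. For unrestricted functions we have not closed the gap between the exponents $(n-2)/2n$ and $(n-1)/2n$.

\para
The basic mechanism is that of \cite{O}, which we know through the account in \cite{T}. A wave is lifted by a Gaussian transform to a positive conserved quaternionic current, and the Monge--Amp\`ere energy of this current is almost superharmonic in a three-dimensional time variable. The idea of comparing it with an incoherent current at the coarsest scale is Temur's. We add three things. We use a current for the Helmholtz equation which extends all the way to the real time axis, so that the $L^p$ norm appears as a Riesz mass and no logarithm is lost. We bound the energy by a product barrier, which costs one logarithm that can be localised. Finally, a doubly dyadic decomposition absorbs this logarithm under assumption \eqref{scale}. No result of \cite{O} or \cite{T} is used. The one substantial result we quote is Alesker's solution of the quaternionic Monge--Amp\`ere equation on a torus.

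\para
Throughout, $d=n-1$, $q=p/2=1+1/d$, $\la x\ra=(1+|x|^2)^{1/2}$, and $\varphi_r(X)=r^{-d}\la X/r\ra^{-100n}$ for $X\in\R^d$. By Cauchy--Schwarz we may always assume that $\delta$ is small.

\section{A Monge--Amp\`ere energy}\label{energy}
\noindent
Identify $\R^3$ with the imaginary quaternions, with basis $(\ee_1,\ee_2,\ee_3)=(i,\jj,i\jj)$. We write $x\in(\R^3)^d$ as $x_j=X_ji+P_j\jj$, where $X\in\R^d$ and $P\in\C^d$. Let $\nabla_j=\sum_a\ee_a\,\partial/\partial x_{j,a}$, acting on the left. For complex-valued $a,b$, and with $\bar\partial_j=\partial/\partial\bar P_j$,
\begin{equation}\label{dirac}
\nabla_j(a+b\jj)=(i\partial_{X_j}a-2\bar\partial_j\bar b)+(i\partial_{X_j}b+2\bar\partial_j\bar a)\jj .
\end{equation}
We also regard functions of $x$ as functions on $\HH^d=\R^{4d}$ which are independent of the real parts. Put $\la\eta,\eta'\ra=\re\eta^*\eta'$ for $\eta,\eta'\in\HH^d$, and $A:B=\re\tr(AB)$. The quaternionic Hessian of a real function $u$ is the Hermitian matrix $Hu=(\nabla_j\bar\nabla_ku)$. Its symbol is $\eta\eta^*$ and its trace is $\Delta u$.

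\para
A Hermitian matrix function $A$ is {\em conserved} if $\sum_j\nabla_jA_{jk}=0$ for every $k$. Equivalently, the real symmetric matrix $\eta\mapsto A\eta$ has divergence-free columns. For imaginary $\ee$ the real matrix $\eta\mapsto A\eta\ee$ is then antisymmetric, with divergence-free columns. So on the torus $\T=(\R^3/L\Z^3)^d$ we have, for real $u$ and $w$,
\begin{equation}\label{parts}
A:Hu=\dv(A\nabla u),\qquad\int\la A\nabla u\,\ee,\nabla w\ra=0 .
\end{equation}

\para
The Moore determinant $\det M$ of a Hermitian matrix is the product of its eigenvalues, and is a real polynomial in its entries; see \cite{A1}. For $M>0$ its differential is $N\mapsto\cof M:N$, where $\cof M=(\det M)M^{-1}$, and $\det(M+s\eta\eta^*)=(1+s\eta^*M^{-1}\eta)\det M$. Put
$$\lambda=L^{-3}\log L,\qquad M_u=\lambda I+Hu,$$
and call $u\in C^\infty(\T)$ {\em admissible} if $M_u>0$. Eventually $L\to\infty$ with all other data fixed, and $o(1)$ refers to this limit.

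\para
The matrix $\cof M_u$ is conserved. Indeed, at a given point its divergence is linear in the tensor $D^3u$, which is a linear combination of cubes $\eta^{\otimes3}$. For such a cube the divergence is, up to sign, the derivative at $s=0$ of $\eta^*\cof(M_u+s\eta\eta^*)$. This expression is independent of $s$, because $\eta^*(M+s\eta\eta^*)^{-1}=\eta^*M^{-1}/(1+s\eta^*M^{-1}\eta)$.

\para
It follows from \eqref{parts} that $\det M_u$ has mean $\lambda^d$. It also follows that, for admissible $u,v$ and smooth nondecreasing $\psi$,
\begin{multline}\label{mono}
\int\psi(v-u)(\det M_v-\det M_u)\\
=-\int_0^1\!\!\int\psi'(v-u)\la\cof M_{u+\theta(v-u)}\nabla(v-u),\nabla(v-u)\ra\,{\rm d}x\,{\rm d}\theta\leq0 .
\end{multline}
This gives the analogue of the Bedford--Taylor comparison principle \cite{BT}:
\begin{equation}\label{compare}
\int_{\{u<v\}}\det M_v\leq\int_{\{u<v\}}\det M_u .
\end{equation}

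\para
We use the following case of Alesker's theorem \cite{A2}: {\em every smooth positive function of mean $\lambda^d$ on $\HH^d/L\Z^{4d}$ equals $\det(\lambda I+Hu)$ for a smooth $u$ with $\lambda I+Hu>0$.} Here $H$ has symbol $\eta\eta^*$ on all of $\HH^d$. Identity \eqref{mono} holds equally in $4d$ variables, and shows that $u$ is unique up to a constant. So $u$ is independent of the real parts if the given function is.

\para
Let $\mu\geq0$ be smooth on $\T$ with mean $\lambda^d-\kappa$, where $\kappa>0$. For $\mu$ of fixed total mass this holds once $L$ is large. Define
$$\mathcal{E}(u)=\int_0^1\!\!\int u\det M_{\theta u}\,{\rm d}x\,{\rm d}\theta,\qquad F(\mu)=\sup_u\Big(\mathcal{E}(u)-\int u\mu\Big)\geq0,$$
the supremum being over admissible $u$ of mean zero. By \eqref{parts}, $\mathcal{E}$ has first variation $\det M_u$ and is concave. The supremum is therefore attained at the solution of
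\begin{equation}\label{MA}
\det M_u=\mu+\kappa .
\end{equation}
An admissible $u$ has $\Delta u\geq-d\lambda$. If it has mean zero, Green's formula gives $u\leq C\lambda L^2$. Hence, for densities of bounded mass,
\begin{equation}\label{order}
\mu\leq\nu\quad\Longrightarrow\quad F(\mu)\leq F(\nu)+o(1).
\end{equation}
For the maximiser $u$, the function $\pi(\theta)=-\partial_\theta^2\mathcal{E}(\theta u)$ is a polynomial of degree less than $d$ which is nonnegative on $[0,1]$. We have $\int_0^1\pi=-\int u\mu$ and $\int_0^1\theta\pi=F(\mu)$, so these two quantities are comparable. Let $u_\mu$ be the solution of \eqref{MA} with maximum $0$. We conclude that
\begin{equation}\label{size}
c\int|u_\mu|\mu-C\lambda L^2\int\mu\leq F(\mu)\leq\int|u_\mu|\mu,\qquad\int|u_\mu|\leq C\lambda L^{3d+2}.
\end{equation}
In particular $\kappa\int|u_\mu|=o(1)$.

\para
The next lemma is a boundary-free form of the energy identity of \cite{O}. We adjoin a variable $z=x_n=ti+\tau\jj\in\R^3$.

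\begin{lemma}\label{super}
Let $A\geq0$ be a smooth conserved $n\times n$ matrix function on $\T\times\Omega$, where $\Omega\subset\R^3$ is open and connected. Let $\mu=A_{nn}$ and $A'=(A_{jk})_{j,k\leq d}$. Then the mean of $\mu(\cdot,z)$ is independent of $z$. If it is less than $\lambda^d$, then $F(\mu(\cdot,z))$ is smooth in $z$ and
$$\Delta_zF(\mu(\cdot,z))\leq\lambda\int_\T\tr A'\,{\rm d}x .$$
\end{lemma}

\begin{proof}
Let $y=(A_{jn})_{j\leq d}$ and $\partial_a=\partial/\partial z_a$. Conservation of the last column gives $\partial_a\mu=-\dv_x(y\ee_a)$, so the mean is constant. Using the other columns as well, we see that $\Delta_z\mu$ is the double divergence in $x$ of the real matrix of $A'$. Thus $\int u\Delta_z\mu=\int A':Hu$ for every real $u$.

\para
Let $u$ be the mean-zero solution of \eqref{MA}, and put $B=\cof M_u=(\mu+\kappa)M_u^{-1}$. The linearised operator $\dv B\nabla$ is elliptic and invertible on functions of mean zero. So $u$ is smooth in $z$ by the implicit function theorem. Since $u$ is a maximiser, $\partial_aF=-\int u\,\partial_a\mu$. Hence
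$$\Delta_zF=\mathcal{I}-\int A':Hu,\qquad\mathcal{I}=-\sum_a\int\partial_au\,\partial_a\mu .$$
Put $\eta=\sum_a(\nabla\partial_au)\ee_a$. The conservation law gives $\mathcal{I}=\int\la\eta,y\ra$. Differentiating \eqref{MA} gives $\partial_a\mu=\dv(B\nabla\partial_au)$, so that also
$$\mathcal{I}=\sum_a\int\la B\nabla\partial_au,\nabla\partial_au\ra=\int\la B\eta,\eta\ra,$$
the cross terms vanishing by \eqref{parts}. As $A\geq0$ implies $yy^*\leq\mu A'$,
$$\mathcal{I}=\int\big(2\la\eta,y\ra-\la B\eta,\eta\ra\big)\leq\int\frac{\la M_uy,y\ra}{\mu+\kappa}\leq\int A':M_u .$$
Since $M_u-Hu=\lambda I$, the lemma follows.
\end{proof}

\noindent
We need one lower and one upper bound for $F$.

\begin{lemma}\label{below}
Let $w(X)\geq0$ be smooth and periodic, and let $0<s<1$. If $\mu(X,P)\geq s^{-2d}w(X)$ for $|P|\leq s$, then
$$F(\mu)\geq c_n\log(1/s)\int w^q\,{\rm d}X-C,$$
where $C$ depends only on $n$, $L$ and a bound for $\|w\|_{C^2}$.
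\end{lemma}

\begin{proof}
Let $u=u_\mu\leq0$ and $h=\int w^q$. Let $m_w(r)$ be the mean of $\int wu\,{\rm d}X$ over $|P|=r$. For a unit vector $\beta\in\C^d$, the inequality $\beta^*M_u\beta\geq0$ reads
$$\lambda+\Delta_\beta u+(\re\beta\cdot\partial_X)^2u+(\im\beta\cdot\partial_X)^2u\geq0,$$
where $\Delta_\beta$ is the Laplacian in $P$ along $\C\beta$. Evaluate this at $P=r\beta$, integrate in $X$ against $1$ or $w$, and average over $\beta$. This gives
$$r^{-1}(rm_1')'\geq-C,\qquad r^{-1}(rm_w')'\geq-C(1+|m_1|).$$
So $m_1+Cr^2$ is a nondecreasing convex function of $\log r$. It is bounded above at $r=2$, and bounded below at $r=1$ because $\int|u|\leq C$. Hence $|m_1(r)|\leq C\log(2/r)$ for $r\leq1$. It follows that $rm_w'+Cr$ is nondecreasing on $[0,1]$.

\para
For $|P|\leq s$ the arithmetic--geometric mean inequality gives
$$\Delta_Pu+\Delta_Xu+d\lambda=\tr M_u\geq\mu^{1/d}\geq s^{-2}w^{1/d}.$$
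Integrating against $w$ over this region, we get $sm_w'(s)\geq c_nh-Cs$. Thus $rm_w'\geq c_nh-Cr$ on $[s,1]$, and $rm_w'\geq-Cr$ on $[0,s]$. Since $m_w(1)\leq0$, we have $-m_w(r)\geq c_nh\log(1/s)-C$ for $r\leq s$. Now apply \eqref{size} and the hypothesis on $\mu$.
\end{proof}

\noindent
For a density on $\R^{3d}$, $F$ will mean the energy of its periodisation. Given $R\geq1$, $X^0\in\R^d$ and $K_1,\dots,K_d\geq2$, put
\begin{equation}\label{weight}
Y_j=\frac{X_j-X_j^0}{K_j\sqrt R},\qquad\omega_j(x_j)=\frac{\la Y_j\ra^{-2}\la P_j/\sqrt R\ra^{-4}}{R\log K_j},\qquad\omega=\prod_{j=1}^d\omega_j .
\end{equation}

\begin{lemma}\label{above}
If $\nu\geq0$ has smooth periodisations and $\nu/\omega$ is bounded, then
$$F(\nu)\leq C_n\int_{\R^{3d}}\nu^q\omega^{-1/d}+o(1).$$
\end{lemma}

\begin{proof}
Replace $\nu$ and $\omega_j$ by their periodisations. By H\"older's inequality this does not increase the integral. For large $L$, the $\omega_j$-mass of a ball of radius $r$ is $\lesssim\min(r^3/R,\,r,\,K_j\sqrt R)/\log K_j$. The Green function of $\R^3/L\Z^3$ is $O(1/|x|)$ on the fundamental cube. So $\Delta v_j=\omega_j-\bar\omega_j$, where $\bar\omega_j$ is the mean, has a solution with $|v_j|\lesssim1$. Adjust constants so that $v=\sum v_j(x_j)$ satisfies $-C_1\leq v\leq0$, with $C_1=C_1(n)$.

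\para
Fix $T>0$. If $L$ is large then $T\bar\omega_j\leq\lambda$. For $0<\theta\leq T$ the matrix $M_{\theta v}$ is then diagonal, with entries at least $\theta\omega_j$. Let $u=u_\nu$, $y>0$ and $\theta=\min(y,T)$. By \eqref{compare}, applied to $u$ and $\theta v-C_1y$,
$$\min(y,T)^d\int_{\{|u|>2C_1y\}}\omega\leq\int_{\{|u|>C_1y\}}(\nu+\kappa).$$
Integrating in $y$ we obtain, with $C_2=C_2(n)$,
$$\int|u|\min(|u|,T)^d\omega\leq C_2\int|u|\nu+o(1).$$
Choose $T$, independently of $L$, so that $2C_2\nu\leq T^d\omega$. The set where $2C_2\nu\leq\min(|u|,T)^d\omega$ carries at most half of $\int|u|\nu$, up to $o(1)$. On its complement $|u|\leq(2C_2\nu/\omega)^{1/d}$. The lemma now follows from \eqref{size}.
\end{proof}

\section{An estimate in terms of one slice}
\noindent
For $\widehat f\in C^\infty(\R^d)$ supported in $|\xi'|\leq1/2$, put
$$U_tf(X)=\int e^{i(X\cdot\xi'+t\xi_n)}\widehat f(\xi')\,{\rm d}\xi',\qquad\xi_n=(1-|\xi'|^2)^{1/2},\qquad v(\xi')=\xi'/\xi_n,$$
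with $\widehat f$ normalised so that $U_0f=f$. Then
\begin{equation}\label{commute}
X_jU_t=U_t\big(X_j+tv_j(D)\big).
\end{equation}
A sum $f=\sum f_\alpha$ of such functions is an {\em $R$-decomposition} if each $\widehat{f_\alpha}$ is supported within $O(R^{-1/2})$ of a point $\xi_\alpha'$ with $|\xi'_\alpha|\leq1/2$, and each ball of radius $R^{-1/2}$ contains $O(1)$ of these points. We write $v_\alpha=v(\xi_\alpha')$, and $\xi_\alpha$ for the point of the sphere above $\xi'_\alpha$.

\begin{proposition}\label{slice}
Let $R\geq1$, let $f=\sum f_\alpha$ be an $R$-decomposition, and let $t_0\in\R$. Put
$$\rho(X)=\sum_\alpha R^{d/2}\int_{|v-v_\alpha|\leq R^{-1/2}}(\varphi_{\sqrt R}*|f_\alpha|^2)(X-t_0v)\,{\rm d}v .$$
Then, for any $X^0$ and $K_j$ as in \eqref{weight},
$$\int_{-R}^R\|U_tf\|_p^p\,{\rm d}t\lesssim(R+|t_0|)\prod_{j=1}^d(\log K_j)^{1/d}\int\rho^q\la Y\ra^2\,{\rm d}X .$$
\end{proposition}

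\begin{proof}
Call the left-hand side $\mathcal{J}$.

\para
{\em The current.} Write $X_n=t$, $P_n=\tau$ and $\PP=(P,\tau)\in\C^n$. For $\zeta\in\C\setminus\{0\}$ let $\hat\zeta=\zeta/|\zeta|$ and $\mathbf{m}=-i\hat\zeta\jj$. Since $\mathbf{m}^2=-1$, the map $\iota(a+ib)=a+b\mathbf{m}$, for $a,b\in\R$, embeds $\C$ in $\HH$. Define
$$G=|\zeta|^{-n/2}\exp\Big(-\frac{|\PP-\zeta\xi|^2}{2|\zeta|}\Big),\qquad V_0=1,\qquad V_j=\frac12\Big(\frac{P_j}\zeta+\xi_j\Big)\quad(1\leq j\leq n),$$
$$\chi_j=\int V_j\,G\;\iota\big(e^{i(X\cdot\xi'+t\xi_n)}\widehat f(\xi')\big)\,{\rm d}\xi',\qquad A_{jk}=\int_\C\chi_j\bar\chi_k\,{\rm d}\zeta\quad(1\leq j,k\leq n),$$
where ${\rm d}\zeta$ is area measure. Since $\xi_n\geq1/2$,
\begin{equation}\label{decay}
\frac{|\PP-\zeta\xi|^2}{|\zeta|}\geq\frac{|P-\zeta\xi'|^2+|\tau|^2}{|\zeta|}+\frac{|\zeta|}4-2|\tau| .
\end{equation}
So for $\tau\neq0$ the integrands decay rapidly as $\zeta\to0$ or $\infty$. The matrix $A\geq0$ is smooth there, and is Schwartz in $x$, locally uniformly in $z$.

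\para
We claim that $A$ is conserved. Put $P_0=\zeta$, nothing depending on $X_0$. It is enough to show that $\sum_{j=0}^n\nabla_j(\chi_j\bar\chi_k)=0$ for $k\geq1$, since the term $j=0$ integrates to zero in $\zeta$. Write $\chi_j\bar\chi_k$ as a double integral over two frequencies $y\pm e$, and symmetrise in them. Both lie on the sphere, so $e\cdot y=0$. Put
$$Z=\PP/\zeta-y,\quad W=\tfrac12(\PP/\zeta+y),\quad W_0=1,\quad e_0=0,\quad\Gamma=|\zeta|^{-n}\exp\big(-|\zeta|(|Z|^2+|e|^2)\big).$$
Up to a real factor depending only on the frequencies, the integrand is $a_{jk}+b_{jk}\jj$, where
$$a_{jk}=\Gamma\cos\theta\,\big(2W_j\bar W_k-\tfrac12e_je_k\big),\qquad b_{jk}=-i\hat\zeta\,\Gamma\sin\theta\,(e_jW_k-W_je_k),$$
and $\theta=2e\cdot(X,t)+\text{const}$. We have $2e\cdot W=e\cdot Z$. The vector field $\sum_{j\geq0}\bar W_j\bar\partial_j$ multiplies both $|\PP-\zeta y|^2$ and $|\zeta|$ by $1/(2\bar\zeta)$, and its divergence is $n/(2\bar\zeta)$. Therefore
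$$\sum_j\bar\partial_j(\bar W_j\Gamma)=-\tfrac12\hat\zeta|e|^2\Gamma .$$
Also $\sum_je_j\bar\partial_j\Gamma=-\hat\zeta(e\cdot Z)\Gamma$, $\sum_je_j\bar\partial_j\bar W_k=e_k/(2\bar\zeta)$ and $\bar\partial_0(\bar\zeta/|\zeta|)=1/(2|\zeta|)$. These identities give
\begin{align*}
2\sum_j\bar\partial_j\bar b_{jk}&=i\,\Gamma\sin\theta\,\big(|e|^2e_k-2(e\cdot Z)\bar W_k\big)=i\sum_j\partial_{X_j}a_{jk},\\
2\sum_j\bar\partial_j\bar a_{jk}&=\hat\zeta\,\Gamma\cos\theta\,\big((e\cdot Z)e_k-2|e|^2W_k\big)=-i\sum_j\partial_{X_j}b_{jk}.
\end{align*}
By \eqref{dirac} this proves the claim.

\para
Let $\mu=A_{nn}$ and $F_1(z)=F(\mu(\cdot,z))$. Plancherel's theorem in $X$ and \eqref{decay} show that, for $|z|\leq4R$,
$$\int\tr A\,{\rm d}x\leq C_{f,R}\int_0^\infty(1+s^{-1})\exp\Big(-\frac{|\tau|^2}{2s}-\frac s8\Big){\rm d}s\leq\frac{C_*}{|\tau|},$$
with $C_*$ depending on $f$ and $R$ but not on $L$. Apply Lemma \ref{super} to the periodisation of $A$. Since $\Delta_z|\tau|=1/|\tau|$, the function $F_1-C_*\lambda|\tau|$ is superharmonic on $\{|z|<4R,\ \tau\neq0\}$.

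\para
{\em The axis.} Let $s=|\tau|$ be small, $|P|\leq s$ and $s^2\leq|\zeta|\leq2s^2$. Then
$$\chi_n=\frac\tau{2\zeta}|\zeta|^{-n/2}\exp\Big(-\frac{|\PP|^2}{2|\zeta|}\Big)\big(\iota(U_tf(X))+O_f(s)\big).$$
Integrating over these $\zeta$ gives $\mu\gtrsim s^{-2d}|U_tf(X)|^2$ for small $s$, uniformly on compact subsets of $\{U_tf(X)\neq0\}$. So there is $w(X,t)\geq0$ in $C_c^\infty(\R^d\times(-R,R))$ with $\iint w^q\gtrsim\mathcal{J}$, such that $\mu\geq s^{-2d}w$ for $|P|\leq s$ and all small $s$. Put
$$h(t)=\int w^q\,{\rm d}X,\qquad\Psi(z)=\int\frac{h(t')\,{\rm d}t'}{|z-t'i|}.$$
As $\tau\to0$ we have $\Psi=2h(t)\log(1/|\tau|)+O(1)$. By Lemma \ref{below}, there is $c=c(n)>0$ such that, for each fixed large $L$ and each $\varepsilon>0$, the superharmonic function
$$F_1-C_*\lambda|\tau|-c\Psi+\varepsilon\log(4R/|\tau|)$$
tends to $+\infty$ as $\tau\to0$, uniformly in $t$. We have $\Psi\leq\int h/(3R)$ on $|z|=4R$, and $\Psi\geq\int h/(2R)$ on $|z|\leq R$. The minimum principle, followed by $\varepsilon\to0$, gives
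\begin{equation}\label{axis}
F_1(z)\geq c'\mathcal{J}/R-o(1)\qquad(|z|\leq R,\ \tau\neq0).
\end{equation}

\para
{\em The coarsest scale.} Let $z_1=\frac12R\jj$ and $|z-z_1|\leq R/4$, so that $|z|\leq R$ and $|\tau|\geq R/4$. Put $\Theta=|\PP-\zeta\xi|^2/|\zeta|$. Considering the last coordinate when $|\zeta|\leq R/8$ or $|\zeta|\geq4R$, we see that $|\zeta|/R+R/|\zeta|\lesssim1+\Theta$ for all $\zeta$. Hence also $|\PP-\zeta\xi_\alpha|/\sqrt R\lesssim1+\Theta$ when $|\xi-\xi_\alpha|\lesssim R^{-1/2}$. For such $\xi$, each derivative $(R^{-1/2}\partial_{\xi'})^\gamma(V_nG)$ is therefore at most
$$C_\gamma R^{-n/2}(1+\Theta)^{C_\gamma}\exp(-\Theta/2)\lesssim_\gamma R^{-n/2}\epsilon_\alpha,\qquad\epsilon_\alpha=\exp\Big(-c\,\frac{|\PP-\zeta\xi_\alpha|}{\sqrt R}-c\,\frac R{|\zeta|}\Big).$$
After its affine part at $\xi'_\alpha$ is removed, the phase $t\xi_n$ has bounded derivatives at the same scale. We treat $\re V_n$ and $\im V_n$ separately and integrate by parts in the resulting kernels. This gives
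$$|\chi_n|\lesssim R^{-n/2}\sum_\alpha\epsilon_\alpha\,(\varphi_{\sqrt R}*|f_\alpha|)(X-tv_\alpha).$$
Now $\sum_\alpha\epsilon_\alpha\lesssim1$ and $|\PP-\zeta\xi_\alpha|\gtrsim|\tau-\zeta\xi_{\alpha,n}|+|P-\tau v_\alpha|$. By Cauchy--Schwarz and integration in $\zeta$,
$$\mu(x,z)\lesssim\sum_\alpha b_\alpha(x-v_\alpha z),\qquad b_\alpha(x)=(\varphi_{\sqrt R}*|f_\alpha|^2)(X)\,R^{-d}\la P/\sqrt R\ra^{-100n}.$$
Translations of size $O(\sqrt R)$ change $b_\alpha$ by a bounded factor. So for these $z$, and a suitable constant $C$, we have $\mu\leq\nu$, where $\nu=\tilde A_{nn}$ and
$$\tilde A(x,z)=C\sum_\alpha R^{d/2}\int_{|v-v_\alpha|\leq R^{-1/2}}b_\alpha(x-vz)\,(v,1)\otimes(v,1)\,{\rm d}v .$$

\para
{\em Conclusion.} The matrix $\tilde A\geq0$ is smooth for all $z\in\R^3$. It is conserved, because $\nabla_n+\sum_jv_j\nabla_j$ annihilates $b_\alpha(x-vz)$. By Lemma \ref{super}, the function $F_2(z)=F(\nu(\cdot,z))\geq0$ satisfies $\Delta F_2\leq o(1)$ uniformly on $\R^3$. By \eqref{order} and \eqref{axis}, $F_2\geq c'\mathcal{J}/R-o(1)$ for $|z-z_1|\leq R/4$.

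\para
Let $z_0=t_0i$ and $R'=2|z_0-z_1|$. On the shell $R/4\leq|z-z_1|\leq R'$ compare $F_2$ with the harmonic function $\frac14c'\mathcal{J}(|z-z_1|^{-1}-1/R')$. This gives
$$\mathcal{J}\lesssim(R+|t_0|)F_2(z_0)+o(1).$$
Finally, $\nu(x,z_0)=C\rho(X)R^{-d}\la P/\sqrt R\ra^{-100n}$. Apply Lemma \ref{above}, integrate in $P$, and let $L\to\infty$.
\end{proof}

\section{Proof of Proposition \ref{step}}
\noindent
For data concentrated near the origin, the logarithm in Proposition \ref{slice} can be made small.

\begin{lemma}\label{shell}
Let $f=\sum f_\beta$ be an $r$-decomposition and let $\Lambda\geq2$. Suppose that $\|\partial^\gamma\widehat{f_\beta}\|_2^2\leq C_\gamma(\Lambda\sqrt r)^{2|\gamma|}m_\beta$ for all $\gamma$. Then
$$\int_{r/\Lambda\leq|t|\leq r}\|U_tf\|_p^p\,{\rm d}t\lesssim\sqrt r\,\log\Lambda\sum_\beta m_\beta^q .$$
If $\Lambda^2\geq\sqrt r$, the integral may be taken over all of $|t|\leq r$.
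\end{lemma}

\begin{proof}
Group the points $\xi'_\beta$ into grid cubes $B$ of side $\Lambda^2r^{-1/2}$. Let $f_B$ be the corresponding sums, and let $v_B$ be one of the $v_\beta$ with $\beta\in B$. Apply Proposition \ref{slice} to $f_B$ with $R=r$, $t_0=\Lambda r$, $X^0=t_0v_B$ and $K_j=\Lambda^3$. The hypothesis gives $\rho\lesssim\sum_{\beta\in B}m_\beta\varphi_{\Lambda\sqrt r}(X-t_0v_\beta)$. The points $t_0v_\beta$ lie in $|Y|\lesssim1$, and each ball of radius $\Lambda\sqrt r$ contains $O(1)$ of them. So $\int\rho^q\la Y\ra^2\lesssim(\Lambda\sqrt r)^{-1}\sum_{\beta\in B}m_\beta^q$, and
\begin{equation}\label{onecube}
\int_{-r}^r\|U_tf_B\|_p^p\,{\rm d}t\lesssim\sqrt r\,\log\Lambda\sum_{\beta\in B}m_\beta^q .
\end{equation}
If $\Lambda^2\geq\sqrt r$ there are $O(1)$ cubes, and we are done.

\para
Otherwise put $Y_B=(X/t-v_B)\sqrt r/\Lambda^2$. Since $\sum_B\la Y_B\ra^{-2n}\lesssim1$, we have $|U_tf|^p\lesssim\sum_B|\la Y_B\ra^{2n}U_tf_B|^p$. By \eqref{commute},
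$$Y_BU_t=U_t\Big(\frac r{\Lambda t}\cdot\frac X{\Lambda\sqrt r}+\frac{\sqrt r\,(v(D)-v_B)}{\Lambda^2}\Big).$$
The components of $X/(\Lambda\sqrt r)$ and of $\sqrt r(v(D)-v_B)/\Lambda^2$ preserve the hypotheses on $f_\beta$ for $\beta\in B$. Thus $\la Y_B\ra^{2n}U_tf_B$ is a polynomial of degree at most $2n$ in $r/(\Lambda t)\in[-1,1]$, whose coefficients are waves obeying \eqref{onecube}. Summing over $B$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $R=1/\delta$. Constants may now depend on $K$. Splitting the indices into $O(1)$ groups and rotating, we may assume that $\xi_{\alpha,n}>0$ and $|\xi'_\alpha|\leq1/8$. Define
$$Q(s)=s^{-1}\sum_B\Big(\sum_{\xi'_\alpha\in B}\|g_\alpha\|_2^2\Big)^q,\qquad\mathcal{Q}=\int_{R^{-1/2}}^1Q(s)\frac{{\rm d}s}s,$$
where $B$ runs over a grid of cubes of side $s$. Since $d(q-1)=1$, H\"older's inequality gives $Q(s')\lesssim Q(s)$ for $s\leq s'$. Also $Q(s')\sim Q(s)$ when $s'\sim s$. We compare the $p$th power of each side of \eqref{local} with $\mathcal{Q}$.

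\para
Let $T_k$ be the average over rotations with respect to a smooth probability density adapted to $\|O-I\|\leq2^{-k}R^{-1/2}$. Put $g_\alpha^0=T_0g_\alpha$ and $g_\alpha^k=(T_k-T_{k-1})g_\alpha$ for $k\geq1$. Differences and invariant derivatives of these densities have integral zero. Hence \eqref{scale} gives
\begin{equation}\label{pieces}
\|\nabla^lg_\alpha^k\|_2^2\lesssim_l2^{-k}(2^k\sqrt R)^{2l}\|g_\alpha\|_2^2\qquad(k,l\geq0).
\end{equation}
Each $g^k_\alpha$ is supported within $O(R^{-1/2})$ of $\xi_\alpha$. We have $\ext{g_\alpha^k}(X,t)=U_tf_\alpha^k(X)$, where $\widehat{f_\alpha^k}=g_\alpha^k/\xi_n$.

\para
{\em The right-hand side.} For a large fixed $k$ we have $\|T_kg_\alpha-g_\alpha\|_2\leq\frac1{10}\|g_\alpha\|_2$. By \eqref{commute} and \eqref{pieces}, for $|t|\leq R$ the extension of $T_kg_\alpha$, multiplied by $|X-tv_\alpha|$, has $L^2({\rm d}X)$ norm $\lesssim\sqrt R\|g_\alpha\|_2$. Plancherel's theorem and Chebyshev's inequality now give
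$$\int_{|X-tv_\alpha|\leq C\sqrt R}|\ext{g_\alpha}(X,t)|^2\,{\rm d}X\gtrsim\|g_\alpha\|_2^2 .$$
Let $\sqrt R\leq t\leq R/2$. For $\xi'_\alpha$ in a cube $B$ of side $\sqrt R/t$, these regions lie in one ball of radius $O(\sqrt R)$. The balls belonging to different $B$ have bounded overlap, and lie in the slice of $B(0,R)$ at height $t$. By H\"older's inequality on each ball, the integral of $(\sum_\alpha|\ext{g_\alpha}|^2)^q$ over this slice is $\gtrsim t^{-1}Q(\sqrt R/t)$. Integrating in $t$, we find that the $p$th power of the norm on the right of \eqref{local} is $\gtrsim\mathcal{Q}$.

\para
{\em The left-hand side.} Let $r_j=2^{1-2^j}R$ for $0\leq j\leq j_*$, where $j_*$ is the first index with $r_j\leq R^{4/5}$. Then $r_0=R$ and $r_{j_*}\geq R^{3/5}/2$. Cut $f^k=\sum_\alpha f_\alpha^k$ by a smooth partition of unity in frequency at scale $r_j^{-1/2}$. By \eqref{pieces} and bounded overlap, Lemma \ref{shell} applies with
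$$r=r_j,\qquad\Lambda=2^{k+2^j},\qquad m_\beta=2^{-k}\sum_{|\xi'_\alpha-\xi'_\beta|\leq Cr_j^{-1/2}}\|g_\alpha\|_2^2 .$$
We have $r_j/\Lambda\leq r_{j+1}$ for $j<j_*$, and $\Lambda^2\geq\sqrt{r_j}$ for $j=j_*$. So the time ranges cover $[-R,R]$, and
$$\int_{-R}^R\|U_tf^k\|_p^p\,{\rm d}t\lesssim(k+1)2^{-kq}\sum_j2^jQ(r_j^{-1/2}).$$
For $j\geq1$ the interval $[r_{j-1}^{-1/2},r_j^{-1/2}]$ has logarithmic length $\sim2^j$, and $Q\gtrsim Q(r_j^{-1/2})$ on it. Also $Q(R^{-1/2})\lesssim\mathcal{Q}$. So the sum over $j$ is $\lesssim\mathcal{Q}$. Taking $p$th roots and summing over $k$ completes the proof.
\end{proof}

\section{Proof of Proposition \ref{upper}}\label{secupper}
\noindent
The first assertion follows from the second, with $K_j=2\delta^{-1/2}$, after splitting the indices into $O(1)$ groups and rotating. Let $R=1/\delta$ and $\mathcal{L}=\prod_j(\log K_j)^{1/d}$. We first show that
\begin{equation}\label{smoothing}
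\int_{-R}^R\|U_tf\|_p^p\,{\rm d}t\lesssim R\,\mathcal{L}\,\Big\|\Big(\sum_\alpha|f_\alpha|^2\Big)^{1/2}\Big\|_{L^p(\R^d)}^p
\end{equation}
for every $R$-decomposition whose frequencies satisfy $|\xi'|\leq1/4$ and $|\xi_j|\lesssim K_jR^{-1/2}$.

\para
Let $\eta$ be a Schwartz function with compact Fourier support whose integer translates sum to $1$. For $k\in\Z^d$ put $Y^k_j=X_j/(K_j\sqrt R)-k_j$. Then
$$|U_tf|^p\lesssim\sum_k\big|\la Y^k\ra^{2n}U_t(\eta(Y^k)f)\big|^p .$$
By \eqref{commute}, $\la Y^k\ra^{2n}U_t(\eta(Y^k)f)$ is a linear combination of $O(1)$ terms $(t/R)^lU_th$. Here $h=\sum h_\alpha$, and $h_\alpha$ comes from $\eta(Y^k)f_\alpha$ by applying at most $2n$ of the operators $Y_j^k$ and $\sqrt R\,v_j(D)/K_j$. Near $\xi'_\alpha$ the latter multipliers are bounded, together with their derivatives at scale $R^{-1/2}$. So $\sum h_\alpha$ is an $R$-decomposition, and
$$|h_\alpha|^2\lesssim\la Y^k\ra^{-4n}\,\varphi_{\sqrt R}*|f_\alpha|^2 .$$
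Apply Proposition \ref{slice} to $h$ with $t_0=0$ and $Y=Y^k$. Summing over $k$ and using Young's inequality gives \eqref{smoothing}.

\para
For $m\geq1$, cut each $f_\alpha$ smoothly into $O(2^{md})$ pieces at frequency scale $2^{-m}R^{-1/2}$. The square of the modulus of each piece is $\lesssim\varphi_{2^m\sqrt R}*|f_\alpha|^2$. Applying \eqref{smoothing} with $4^mR$ and $2^mK_j$, we see that it remains true on $|t|\leq4^mR$ with an extra factor $2^{Cm}$.

\para
Now let $f=\sum f_\alpha$ be a function on $\R^n$ as in the proposition. On its Fourier support $|\xi_n-(1-|\xi'|^2)^{1/2}|\lesssim1/R$. So for a suitable fixed Schwartz function $\psi$,
$$f(\cdot,t)=\frac1R\int\psi(s/R)\,U_s\big[f(\cdot,t-s)\big]\,{\rm d}s .$$
By H\"older's inequality and the previous paragraph,
$$\|f\|_p^p\lesssim\frac1R\iint|\psi(s/R)|\,\big\|U_s[f(\cdot,t)]\big\|_p^p\,{\rm d}s\,{\rm d}t\lesssim\mathcal{L}\int_{\R^n}\Big(\sum_\alpha|f_\alpha|^2\Big)^{p/2}.$$
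Since $dp=2n$, this is the required estimate.\qed

\section{Proof of Proposition \ref{lower}}
\noindent
We make wave packets focus in one variable for a short time. During that time we compress them in the other $d-1$ variables by a Besicovitch construction, in the spirit of Fefferman's argument for the disc \cite{FD}. Let $R=1/\delta$, and let $J$ be the largest integer with $4^J\leq K^{1/(4n)}$. Put
$$N=4^J,\qquad M=J^{d-1},\qquad\ell=cM^{-2},\qquad\mathcal{N}=MN^{d-1},$$
where $c=c(n)$ is small.

\para
The Besicovitch set is a variant of the one in \cite{K}. Writing $\{\cdot\}$ for the fractional part, let
$$a(v)=-\frac1J\sum_{j=1}^J2^{-j}\{2^jv\}=-v+\frac1J\sum_{j=1}^J2^{-j}\lfloor2^jv\rfloor .$$
Let $\mathcal{V}$ be the set of $v\in[0,1)\cap(10/N)\Z$ with $\{2^jv\}\leq1-1/(4J)$ for $1\leq j\leq J$. At most $N/40+2^{J+1}$ points are excluded, so $\#\mathcal{V}\sim N$.

\para
Let $v<v'$ in $\mathcal{V}$. The increment of $2^{-j}\lfloor2^jv\rfloor$ between them is at most $v'-v+2^{-j}$, and vanishes unless $2^{-j}\leq4J(v'-v)$. Hence
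\begin{equation}\label{lip}
|a(v')-a(v)|\leq8|v'-v|\qquad(v,v'\in\mathcal{V}).
\end{equation}
If $0\leq\theta\leq1$ and $k=\lfloor J\theta\rfloor$, then
$$a(v)+\theta v=\frac1J\sum_{j\leq k}2^{-j}\lfloor2^jv\rfloor+\Big(\theta-\frac kJ\Big)v-\frac1J\sum_{j>k}2^{-j}\{2^jv\}.$$
This varies by at most $2^{1-k}/J$ on each dyadic interval of length $2^{-k}$. Put $\gamma_v(T)=N(\ell a(v)+Tv)$. For $0\leq T\leq\ell$ it follows that
\begin{equation}\label{compress}
\Big|\bigcup_{v\in\mathcal{V}}[\gamma_v(T)-1,\gamma_v(T)+1]\Big|\lesssim\ell N/J+2^J\lesssim\ell N/J .
\end{equation}

\para
We use the variables $\eta=\sqrt R\,\xi'$, $y=X/\sqrt R$ and $T=t/R$. Put
$$\Phi(\eta)=R-R(1-|\eta|^2/R)^{1/2}=|\eta|^2/2+O(|\eta|^4/R).$$
For $1\leq k\leq M$ and $v=(v_2,\dots,v_d)\in\mathcal{V}^{d-1}$, choose $\xi_\alpha$ in the upper hemisphere so that $\eta_\alpha=\sqrt R\,\xi'_\alpha$ is within distance $1$ of $(10k,Nv)$. These indices $\alpha=\alpha(k,v)$ are distinct. Let $\phi\geq0$ be a bump function supported in $B(0,1/10)$, and let $b_v=(0,\gamma_{v_2}(0),\dots,\gamma_{v_d}(0))$. Define
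$$f_\alpha(y,T)=\pm\int e^{i((y-b_v)\cdot\eta-T\Phi(\eta))}\phi(\eta-\eta_\alpha)\,{\rm d}\eta,$$
with a sign depending only on $v$. Then $e^{it}f_\alpha=\ext{g_\alpha}$, where $g_\alpha$ is supported in $E_\alpha$ and $\|\nabla g_\alpha\|_2\lesssim N\sqrt R\|g_\alpha\|_2$. In particular \eqref{scale} holds.

\para
{\em The sum.} Fix $v$ and consider the set
$$0\leq T\leq\ell,\qquad|y_1|\leq c/M,\qquad|y_j-\gamma_{v_j}(T)|\leq c\quad(2\leq j\leq d).$$
Write $\eta=(0,Nv)+\beta$, so that $|\beta_1|\leq12M$ and $|\beta_j|\leq2$ for $j\geq2$. On this set the phase, apart from a term independent of $\beta$, is
$$\beta\cdot\big(y-b_v-T(0,Nv)\big)-T|\beta|^2/2+O(\ell N^4/R)=O(c).$$
So $|\sum_kf_{\alpha(k,v)}|\gtrsim M$ there. Let $\Omega$ be the union of these sets. In the original variables it lies in $B(0,R)$, and by \eqref{compress} we have $|\Omega|\lesssim\ell M^{-1}(\ell N/J)^{d-1}$. Averaging over the signs, we can choose them so that $\int_\Omega|\sum f_\alpha|^2\gtrsim\ell\mathcal{N}$. By H\"older's inequality,
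\begin{equation}\label{big}
\int_\Omega\Big|\sum_\alpha f_\alpha\Big|^p\gtrsim(\ell\mathcal{N})^q|\Omega|^{-1/d}\gtrsim\mathcal{N}J^{1-1/d}.
\end{equation}

\para
{\em The square function.} Let $S^2=\sum|f_\alpha|^2$. Integration by parts gives $S^2\lesssim\la T\ra^Cs_0(y_1,T)\prod_{j\geq2}s(y_j,T)$, where
$$s_0(y,T)=\sum_{k\leq M}\la y-10kT\ra^{-2},\qquad s(y,T)=\sum_{v\in\mathcal{V}}\la y-\gamma_v(T)\ra^{-2}.$$
We have $\int s_0\,{\rm d}y\lesssim M$, $\int s\,{\rm d}y\lesssim N$ and $s_0\lesssim\min(M,1+|T|^{-1})$. For $|T|\geq16\ell$, \eqref{lip} gives $s\lesssim1+|T|^{-1}$. Hence
$$\int_{16\ell\leq|T|\leq1}\int S^p\,{\rm d}y\,{\rm d}T\lesssim\mathcal{N}\int_0^1\min(M,1/T)^{1/d}\,T^{-1+1/d}\,{\rm d}T\lesssim\mathcal{N}\log M,$$
and $\int S^p\,{\rm d}y\lesssim\mathcal{N}|T|^C$ for $|T|\geq1$. For the remaining times we use C\'ordoba's $L^2$ argument \cite{Co}:
$$\int_{|T|\leq16\ell}\int s^2\,{\rm d}y\,{\rm d}T\lesssim N+\sum_{v\neq v'}\frac1{N|v-v'|}\lesssim NJ .$$
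Since $\int s^q\,{\rm d}y\lesssim N(N^{-1}\int s^2\,{\rm d}y)^{1/d}$, H\"older's inequality in $T$ gives
$$\int_{|T|\leq16\ell}\int S^p\,{\rm d}y\,{\rm d}T\lesssim\mathcal{N}M^{1/d}\ell^{1/d}J^{1-1/d}\lesssim\mathcal{N}.$$

\para
Comparing with \eqref{big}, the constant in \eqref{local} satisfies $C^p\gtrsim J^{1-1/d}/\log J$. As $J\sim\log K$, this is the first assertion. For the second, take $K=\delta^{-1/2}$ and multiply every $\ext{g_\alpha}(x)$ by $\psi(\delta x)$. Here $\psi$ is a Schwartz function with Fourier support in the unit ball and $|\psi|\geq1$ on the unit ball. Its rapid decay absorbs the factor $|T|^C$.\qed

\para
{\bf Remark.}
Estimate \eqref{restr} also follows directly from Lemma \ref{shell}. Let $g$ be smooth and supported near the pole, and cut $f=\ext{g}(\cdot,0)$ smoothly into an $R$-decomposition. Take $K_j=\sqrt R$ in Section \ref{secupper}. After translation by $-Rk$, the functions $h$ appearing there satisfy the hypothesis of the lemma with $r=R$, $\Lambda=\sqrt R$ and $m_\alpha=\|f_\alpha\|_2^2$. Since $\la Y^k\ra\sim\la k\ra$ on $B(0,R)$, we may sum over $k$ to obtain
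$$\int_{B(0,R)}|\ext{g}|^p\lesssim\sqrt R\,\log R\sum_\alpha\|f_\alpha\|_2^p\lesssim\log R\,\|g\|_p^p .$$

\end{document}
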